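\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\AAb}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Gd}{\check G}
\newcommand{\la}{\lambda}
\newcommand{\bla}{\boldsymbol\lambda}
\newcommand{\ot}{\otimes}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Pf}{{\rm Pf}}
\newcommand{\Ad}{{\rm Ad}}

\begin{document}

\title{\Large\bf Rigid polygons and decomposable tensors\\
for Langlands dual groups}
\author{Claude}
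\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The geometric Satake correspondence provides the coinvariants of a tensor
product of irreducible representations with a basis labelled by components
of a space of polygons in the affine Grassmannian of the dual group.
We show that if a component has a dense orbit, then its basis vector is the
image of a single decomposable tensor, and that one tensor serves for all
dilations of the polygon. We also show that such rigid polygons exist on
every rational ray of the tensor cone, after a dilation by a factor at most
six. Both results hold in all Lie types. They yield Pfaffian formulas in
type $C$ and a uniform form of the saturation theorem.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:int}

The $R$-matrix presentation of the quantum affine algebras was identified with
the Drinfeld presentation by Ding and Frenkel~\cite{df} in type $A$ and by
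Jing, Liu and Molev~\cite{jlm} in type $C$. One of its attractions is that it
produces closed formulas. In type $A$, certain characters which are a priori
given by Kazhdan--Lusztig polynomials turn out to be single determinants; see
Bazhanov and Reshetikhin~\cite{br} and, for a recent family, Brito and
Chari~\cite{bc}.

The best behaved simple modules, those with a simple tensor square, are
expected to be singled out by a geometric condition, the existence of an open
orbit; see Hernandez and Leclerc~\cite{hl} and Lapid and
M\'\i nguez~\cite{lm,lm2}. In type $A$ the objects on which this condition is
imposed can be viewed as closed chains of lattices over $\CC[[t]]$, that is,
as the Cohen--Macaulay modules of Jensen, King and Su~\cite{jks}. Closed chains
of lattices make sense for any group: they are polygons in its affine
Grassmannian. This raises two questions. Does an open orbit force a closed
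formula, for a reason which does not depend on the type? Do polygons with an
open orbit exist in general? We answer both questions for the bases of tensor
invariants which these polygons label.

To state the result, let $G$ be a complex simple group of adjoint type and let
$\Gd$ be its Langlands dual group, which is simply connected. Set
$\Oc=\CC[[t]]$ and $\Kc=\CC((t))$, and let $\Gr=G(\Kc)/G(\Oc)$ be the affine
Grassmannian with the base point $L_0$. The relative position of two points of
$\Gr$ is a dominant coweight of $G$, or equivalently a dominant weight of
$\Gd$. Fix a tuple $\bla=(\la_1,\dots,\la_n)$ of such weights, not all zero,
with $n\geqslant2$. A {\em polygon of type} $\bla$ is a sequence
\[
M=(L_0,L_1,\dots,L_n),\qquad L_n=L_0,
\]
such that $L_{i-1}$ and $L_i$ are in relative position $\la_i$. The polygons
form a variety $P(\bla)$ acted on by $G(\Oc)$. Its dimension is at most
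\[
d(\bla)=\langle\rho,\la_1+\dots+\la_n\rangle,
\]
where $\rho$ is the half-sum of the positive roots of $G$.

Let $V_\la$ be the irreducible representation of $\Gd$ with the highest weight
$\la$, and set $V(\bla)=V_{\la_1}\ot\dots\ot V_{\la_n}$. By the geometric
Satake correspondence~\cite{mv}, the space of coinvariants $V(\bla)_{\Gd}$ has
a basis $\{c_Z\}$ labelled by the irreducible components $Z$ of $P(\bla)$ of
dimension $d(\bla)$. The dual basis $\{b_Z\}$ of the space of invariant linear
forms on $V(\bla)$ is the {\em Satake basis}, studied in \cite{bgl} and
\cite{fkk}. It is defined in terms of perverse sheaves, and its elements are
hard to write down.

We call a polygon $M$ {\em rigid} if its $G(\Oc)$-orbit has dimension
$d(\bla)$. The closure of the orbit is then one of the components $Z$, and we
write $c_M$ for $c_Z$. The substitution $t\mapsto t^r$ takes $M$ to a polygon
$M^{(r)}$ of type $r\bla$, its {\em dilation}, which is again rigid.

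A nonzero vector $v\in V_\la$ will be called {\em extremal} if it is a highest
vector for some Borel subgroup of $\Gd$. In this case $v^{\ot r}$ lies in the
Cartan component $V_{r\la}\subset V_\la^{\ot r}$, and we denote it by $v^r$.

\begin{mthm}
{\rm(i)} For every rigid polygon $M$ of type $\bla$ there exist extremal
vectors $v_i\in V_{\la_i}$ such that, for all $r\geqslant1$, the image of
\[
v_1^r\ot\dots\ot v_n^r\in V(r\bla)
\]
in the space of coinvariants is a nonzero multiple of $c_{M^{(r)}}$.

\smallskip
{\rm(ii)} Suppose that $\la_1+\dots+\la_n$ belongs to the root lattice of
$\Gd$ and that $P(N\bla)$ is nonempty for some $N\geqslant1$. Then there
exists a rigid polygon of type $m\bla$, where $m$ is either $1$ or a
coefficient of the highest root of $G$.
\end{mthm}

In other words, a rigid polygon for $G$ determines a configuration of flags
for $\Gd$ at which exactly one Satake basis element of each degree is nonzero.
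Every nonempty invariant theory quotient of a product of flag varieties
contains such a point, and only finitely many points arise from rigid polygons
(Corollary~\ref{cor:finite}). The rigidity assumption in part (i) cannot be
dropped, even for $\Gd={\rm SL}_2$ (Example~\ref{ex:fail}).

For the proof of part (i) we replace $t$ by the polynomial $t^r(t-s)^{r'}$.
This gives a family of polygons in the Beilinson--Drinfeld Grassmannian which
joins $M^{(r+r')}$ to the pair $(M^{(r)},M^{(r')})$. Rigidity implies that the
whole space of polygons is smooth over the $s$-line along this family. It
follows that the vectors $c_{M^{(r)}}$ define a character of the ring of
invariants, and so a point. For part (ii) we show that the components of the
limit as $t\to0$ of the variety
\[
\{(k_1,\dots,k_n)\in G^n\ |\ k_1t^{\la_1}\cdots k_nt^{\la_n}=1\}
\]
give rise to rigid polygons. We then bound the dilation factor by sliding the
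vertices inside an alcove.

The sliding argument is due to Kapovich, Leeb and Millson~\cite{klm}. What is
added here is that it preserves rigidity, so that the resulting polygon lies
on a component of maximal dimension. The idea that a rigid object for $G$
should produce a point for $\Gd$ is familiar from the work of Heinloth, Ng\^o
and Yun~\cite{hny} on rigid automorphic forms, although we do not use their
results.

We give two applications. For $\Gd={\rm Sp}_{2l}$ and fundamental weights
$\la_i$, the basis vectors $c_Z$ can be regarded as polynomials in the entries
of a symmetric matrix, and part (i) shows that those attached to rigid polygons
are single Pfaffians (Corollary~\ref{cor:pf}). Part (ii) shows that the least
common multiple $k$ of the coefficients of the highest root is a saturation
factor (Corollary~\ref{cor:sat}). The general theorem of Kapovich and
Millson~\cite{km} gives the factor $k^2$. In type $A$ we recover the theorem of
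Knutson and Tao~\cite{kt}; for earlier improvements on $k^2$ in the other
classical types see \cite{bk}, \cite{hs} and \cite{sam}. We do not prove the
conjecture of \cite{km} that the factor is $1$ in all simply laced types. Nor
do we prove a converse to part (i), or obtain character formulas for quantum
affine algebras of type $C$.

\section{Polygons in the affine Grassmannian}\label{sec:pol}

\subsection{The Satake basis}\label{subsec:sat}

We recall the facts which we need from \cite{mv}; see also \cite{h} and
\cite{z2}. Let $\Gr^\la=G(\Oc)\,t^\la L_0$ and let $\Sc_\la$ be the
intersection cohomology sheaf of its closure. The functor of global cohomology
is a tensor equivalence from the category of $G(\Oc)$-equivariant perverse
sheaves on $\Gr$, with the convolution product $*$, to the category of
finite-dimensional representations of $\Gd$. It takes $\Sc_\la$ to $V_\la$. If
$\Ac$ corresponds to a representation $A$, then the stalk $H^0(\Ac)_{L_0}$ is
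the multiplicity space of $\Sc_0$ in $\Ac$, which we identify with the space of
coinvariants $A_{\Gd}$.

Let $Y(\bla)$ be the variety of sequences $(L_0,L_1,\dots,L_n)$ with
consecutive relative positions $\la_1,\dots,\la_n$, where $L_n$ is arbitrary.
It is smooth of dimension $2d$, where $d=d(\bla)$. We give $P(\bla)$ the
structure of the scheme-theoretic fibre over $L_0$ of the map
\[
\pi:Y(\bla)\to\Gr,\qquad (L_0,\dots,L_n)\mapsto L_n.
\]
We have $\dim P(\bla)\leqslant d$. The convolution
$\Sc_{\la_1}*\dots*\Sc_{\la_n}$ is the direct image of a sheaf on a
compactification of $Y(\bla)$ which restricts to $\CC[2d]$ on $Y(\bla)$. The
resulting map
\begin{equation}\label{top}
H^{2d}_c\big(P(\bla),\CC\big)\to
H^0(\Sc_{\la_1}*\dots*\Sc_{\la_n})_{L_0}=V(\bla)_{\Gd}
\end{equation}
is an isomorphism. The vector $c_Z$ is the image of the class of a point in
the top compactly supported cohomology of a smooth dense open subset of $Z$
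which does not meet the other components.

\subsection{Tangent spaces}\label{subsec:tan}

Let $\g$ be the Lie algebra of $G$. For a polygon $M$ denote by
$\g_i\subset\g(\Kc)$ the Lie algebra of the stabilizer of $L_i$. If
$L_i=hL_0$ with $h\in G(\Kc)$, then $\g_i=\Ad(h)\,\g(\Oc)$. Hence $\g_i$ is an
$\Oc$-lattice which is self-dual with respect to the Killing form. The
dimension of the $G(\Oc)$-orbit of $M$ equals
\begin{equation}\label{a}
a(M)=\dim\,\g_0/(\g_0\cap\dots\cap\g_n)=\dim\,(\g_0+\dots+\g_n)/\g_0,
\end{equation}
where the second equality holds by self-duality. Thus we always have
$a(M)\leqslant d$, with equality exactly for the rigid polygons.

Formula \eqref{a} defines $a(M)$ for a closed sequence with an arbitrary
initial point, and this number is invariant under $G(\Kc)$. We will apply the
terms polygon and rigid to such sequences as well. It is clear from \eqref{a}
that $a(M^{(r)})=r\,a(M)$, so that dilations of rigid polygons are rigid.

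\begin{lem}\label{lem:tan}
The Zariski tangent space to $P(\bla)$ at $M$ has dimension $2d-a(M)$. In
particular, the orbit of a rigid polygon is a smooth open subscheme of
$P(\bla)$.
\end{lem}

\begin{proof}
The tangent space to $Y(\bla)$ at $M$ is spanned by the vectors obtained by
letting $\g_{i-1}$ act on the tail $(L_i,\dots,L_n)$, for $i=1,\dots,n$. Hence
the image of the differential of $\pi$ is $(\g_0+\dots+\g_{n-1})/\g_0$, which
has dimension $a(M)$ by \eqref{a}. This gives the first statement. If $a(M)=d$,
then at every point of the orbit the Zariski tangent space coincides with the
tangent space to the orbit, which gives the second.
\end{proof}

The group of automorphisms of the $\CC$-algebra $\Oc$ acts on $P(\bla)$
through a connected algebraic group and normalizes $G(\Oc)$. It preserves each
component and permutes the open orbits. Therefore
\begin{equation}\label{coord}
\text{\em a change of the coordinate $t$ preserves the orbit of a rigid polygon.}
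\end{equation}

\section{Multiplicativity of the basis vectors}\label{sec:mult}

Throughout this section $M$ is a rigid polygon of type $\bla$, and $r,r'$ are
positive integers. We set $D=(r+r')\,d(\bla)$.

\subsection{The fusion family}\label{subsec:fus}

Let $s$ be the coordinate on $\AAb^1$ and put
\[
f=t^r(t-s)^{r'}.
\]
Let $B$ be the completion of $\CC[s,t]$ along the divisor $f=0$, and let
${\bf Gr}\to\AAb^1$ be the Beilinson--Drinfeld Grassmannian of this divisor.
Its fibre is $\Gr\times\Gr$ for $s\ne0$ and $\Gr$ for $s=0$. It is acted on by
the group scheme ${\bf G}$ over $\AAb^1$ whose group of sections is $G(B)$. On
all varieties considered below this action factors through a smooth quotient of
finite type with connected fibres, for which we keep the notation ${\bf G}$.
The substitution $t\mapsto f$ maps $\Oc$ to $B$ and $\Kc$ to $B[f^{-1}]$. So
each point $L\in\Gr$ defines a section $L(f)$ of ${\bf Gr}$. We write $e$ for
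the unit section $L_0(f)$.

We will use two standard results.

\smallskip\noindent
(F1) The closure ${\bf S}_\la$ of
$\Gr^{r\la}\times\Gr^{r'\la}\times(\AAb^1\setminus0)$ in ${\bf Gr}$ is flat
over $\AAb^1$, and its scheme-theoretic fibre at $s=0$ is the reduced closure
of $\Gr^{(r+r')\la}$; see \cite[Sec.~1.2]{z1} and \cite[Sec.~3.1]{z2}. Hence
the ${\bf G}$-orbit ${\bf S}^\circ_\la$ of the section $f^\la$ is open in
${\bf S}_\la$ and smooth over $\AAb^1$.

\smallskip\noindent
(F2) For equivariant perverse sheaves $\Ac$ and $\Bc$ on $\Gr$, the sheaf
$\Ac\boxtimes\Bc$ over $s\ne0$ has a unique extension $\Ac\circledast\Bc$ to
${\bf Gr}$ which is universally locally acyclic and fibrewise perverse. Up to
a shift, it is the intermediate extension. Its fibre at $s=0$ is $\Ac*\Bc$. The
cohomology sheaves of its direct image on $\AAb^1$ are constant, and this
defines the tensor structure on the functor of global cohomology; see
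\cite[Secs~5 and~6]{mv}.

\smallskip
Let $\overline{\bf Y}$ be the twisted product of
${\bf S}_{\la_1},\dots,{\bf S}_{\la_n}$ over $\AAb^1$, with the proper
convolution map $\pi:\overline{\bf Y}\to{\bf Gr}$. The twisted product
${\bf Y}$ of the ${\bf S}^\circ_{\la_i}$ is an open subset which is smooth over
$\AAb^1$. Set $\overline{\bf P}=\pi^{-1}(e)$ and
${\bf P}=\overline{\bf P}\cap{\bf Y}$. The scheme-theoretic fibres of ${\bf P}$
are
\[
{\bf P}_0=P\big((r+r')\bla\big)\qquad\text{and}\qquad
{\bf P}_s=P(r\bla)\times P(r'\bla),\quad s\ne0.
\]
The polygon $M$ defines a section $M(f)=(L_0(f),\dots,L_n(f))$ of ${\bf P}$.

\begin{lem}\label{lem:open}
The ${\bf G}$-orbit $\Omega$ of the section $M(f)$ is open in ${\bf P}$ and
smooth over $\AAb^1$. Its fibre at $s=0$ is the orbit of $M^{(r+r')}$, and its
fibre at $s\ne0$ is the product of the orbits of $M^{(r)}$ and $M^{(r')}$.
\end{lem}

\begin{proof}
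At $s=0$ the value of the section is $M^{(r+r')}$. For $s\ne0$ the function $f$
is the $r$-th power of a local coordinate at $t=0$, and the $r'$-th power of a
local coordinate at $t=s$. The description of the fibres now follows from
\eqref{coord}.

By Lemma~\ref{lem:tan}, the orbit map ${\bf G}\to{\bf P}$ is smooth on each
fibre over $\AAb^1$. Since ${\bf G}$ is flat over $\AAb^1$, the fibral
criterion of flatness shows that the orbit map is smooth, and that ${\bf P}$ is
flat over $\AAb^1$ along its image. Hence $\Omega$ is open, and it is flat over
$\AAb^1$ with smooth fibres.
\end{proof}

\subsection{Comparison of the fibres}\label{subsec:comp}

The Cartan embeddings $V_{(r+r')\la_i}\to V_{r\la_i}\ot V_{r'\la_i}$ induce a
map
\[
\Delta_{r,r'}:V\big((r+r')\bla\big)_{\Gd}\to
V(r\bla)_{\Gd}\ot V(r'\bla)_{\Gd}.
\]

\begin{prop}\label{prop:mult}
The vector $\Delta_{r,r'}(c_{M^{(r+r')}})$ is a nonzero multiple of
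$c_{M^{(r)}}\ot c_{M^{(r')}}$.
\end{prop}

\begin{proof}
Let $\mathcal F$ be the twisted product on $\overline{\bf Y}$ of the sheaves
$\Sc_{r\la_i}\circledast\Sc_{r'\la_i}$. By (F1) and (F2), its restriction to
${\bf Y}$ is $\CC[2D]$. Set
\[
\Ac=\Sc_{r\la_1}*\dots*\Sc_{r\la_n},\qquad
\Bc=\Sc_{r'\la_1}*\dots*\Sc_{r'\la_n}.
\]
Since $\pi$ is proper, $\pi_*\mathcal F$ is universally locally acyclic. It is
fibrewise perverse and equals $\Ac\boxtimes\Bc$ over $s\ne0$. Therefore
$\pi_*\mathcal F\cong\Ac\circledast\Bc$. At $s=0$ this gives an isomorphism
\begin{equation}\label{shuffle}
(\Sc_{r\la_1}*\Sc_{r'\la_1})*\dots*(\Sc_{r\la_n}*\Sc_{r'\la_n})\cong\Ac*\Bc.
\end{equation}
Its effect on global cohomology can be computed at $s\ne0$, where it is given
by the K\"unneth formula. Each $\Sc_\la$ has its global cohomology in degrees
of one parity. Hence \eqref{shuffle} corresponds, up to an overall sign, to the
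permutation of tensor factors
\[
\bigotimes_{i=1}^n(V_{r\la_i}\ot V_{r'\la_i})\to V(r\bla)\ot V(r'\bla).
\]

Consider the sheaf $\mathcal H=H^0(e^*\pi_*\mathcal F)$ on $\AAb^1$. We will
construct a section of $\mathcal H$ and a morphism from $\mathcal H$ to a
constant sheaf.

Let $p:\Omega\to\AAb^1$ be the projection. By Lemma~\ref{lem:open} it is smooth
with connected fibres of dimension $D$, so that the trace map identifies
$R^{2D}p_!\,\CC$ with the constant sheaf. Since $\Omega$ is open in
$\overline{\bf P}$, proper base change gives a morphism
$R^{2D}p_!\,\CC\to\mathcal H$, and so a global section $\gamma$ of
$\mathcal H$. By \eqref{top}, its value at $s\ne0$ is
$c_{M^{(r)}}\ot c_{M^{(r')}}$.

At $s=0$ the sheaf $\Sc_{r\la_i}*\Sc_{r'\la_i}$ is the direct sum of
$\Sc_{(r+r')\la_i}$ and of sheaves which vanish on $\Gr^{(r+r')\la_i}$. Hence
the value of $\gamma$ at $s=0$ is the image of $c_{M^{(r+r')}}$ under the map
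induced by the inclusions of these summands. These inclusions correspond to
the Cartan embeddings, up to nonzero scalars.

Next, the projections onto the coinvariants define morphisms
$\Ac\to\Sc_0\ot V(r\bla)_{\Gd}$ and $\Bc\to\Sc_0\ot V(r'\bla)_{\Gd}$. Their
fusion product gives a morphism $\kappa$ from $\mathcal H$ to the constant
sheaf with the fibre $V(r\bla)_{\Gd}\ot V(r'\bla)_{\Gd}$. It is the identity
map at $s\ne0$, while at $s=0$ it is the natural projection
\[
\big(V(r\bla)\ot V(r'\bla)\big)_{\Gd}\to V(r\bla)_{\Gd}\ot V(r'\bla)_{\Gd}.
\]
The section $\kappa(\gamma)$ of a constant sheaf takes the same value at $s=0$
and at $s\ne0$. This is the required relation.
\end{proof}

\subsection{Construction of the decomposable tensor}\label{subsec:dec}

Let $\mathcal C\subset V(\bla)$ be the cone which consists of zero and of all
tensors $v_1\ot\dots\ot v_n$ with extremal factors. This is the closure of the
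orbit of a highest vector for the group $\Gd^n$, so that its coordinate ring is
$\bigoplus_{r\geqslant0}V(r\bla)^*$ with the Cartan product. The ring of
invariants
\begin{equation}\label{R}
R=\CC[\mathcal C]^{\Gd}=\bigoplus_{r\geqslant0}R_r,\qquad
R_r=\big(V(r\bla)_{\Gd}\big)^*,
\end{equation}
has the multiplication dual to the maps $\Delta_{r,r'}$. The value of
$b\in R_r$ at $v_1\ot\dots\ot v_n$ is $b(v_1^r\ot\dots\ot v_n^r)$.

\begin{thm}\label{thm:point}
Let $I_r\subset R_r$ be the span of all Satake basis elements other than the
one attached to $M^{(r)}$. Then $I=\bigoplus_{r\geqslant1}I_r$ is an ideal of
$R$, and $R/I$ is a polynomial algebra in one variable of degree one. Moreover,
there exists a point of $\mathcal C$ at which $I$ vanishes and no $R_r$
vanishes.
\end{thm}

\begin{proof}
Regard $c_r=c_{M^{(r)}}$ as a linear function on $R_r$, so that
$I_r=\ker c_r$. By Proposition~\ref{prop:mult}, there are nonzero constants
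$\varkappa_{r,r'}$ with
\[
c_{r+r'}(bb')=\varkappa_{r,r'}\,c_r(b)\,c_{r'}(b'),\qquad
b\in R_r,\quad b'\in R_{r'}.
\]
Hence $I$ is an ideal. Every homogeneous component of $R/I$ is one-dimensional,
and a product of nonzero homogeneous elements of $R/I$ is nonzero. Thus
$R/I=\CC[x]$ with $\deg x=1$. Since $\Gd$ is reductive, the quotient map
$\mathcal C\to{\rm Spec}\,R$ is surjective. Any preimage of the point defined
by $I$ and $x=1$ has the required properties.
\end{proof}

Write the point provided by Theorem~\ref{thm:point} as $v_1\ot\dots\ot v_n$.
The image of $v_1^r\ot\dots\ot v_n^r$ in $V(r\bla)_{\Gd}$ is nonzero and is
annihilated by $I_r$, so it is a nonzero multiple of $c_{M^{(r)}}$. This proves
part (i) of the Main Theorem.

\section{Existence of rigid polygons}\label{sec:ex}

We now assume that $P(N\bla)$ is nonempty for some $N\geqslant1$. We fix a
maximal torus $T\subset G$ and regard the $\la_i$ as its cocharacters.

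\subsection{Components of a flat limit}\label{subsec:lim}

\begin{prop}\label{prop:exist}
For some $r\geqslant1$ there exists a rigid polygon of type $r\bla$.
\end{prop}

\begin{proof}
Set $\ell=(n-1)\dim G$. The equation
\begin{equation}\label{eq}
k_1\tau^{\la_1}k_2\tau^{\la_2}\cdots k_n\tau^{\la_n}=1
\end{equation}
defines a subvariety of $G^n\times\CC^*$ isomorphic to $G^{n-1}\times\CC^*$.
Let $X$ be its closure in $G^n\times\AAb^1$. It is irreducible of dimension
$\ell+1$.

A polygon of type $N\bla$ can be written as
$L_i=k_1t^{N\la_1}\cdots k_it^{N\la_i}L_0$ with $k_i\in G(\Oc)$. The full
product belongs to $G(\Oc)$, and after multiplying $k_1$ on the left by its
inverse we obtain a solution of \eqref{eq} with $\tau=t^N$. Hence $X$ meets the
hyperplane $\tau=0$.

Let $E$ be an irreducible component of the divisor $\tau=0$ on the
normalization of $X$, and let $r$ be its multiplicity. At a general point of
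$E$, both $E$ and the normalization are smooth, and the finite map $E\to G^n$
is an immersion. Choose local analytic coordinates $t,z_1,\dots,z_\ell$ centred
at such a point, with $\tau=t^r$. We obtain a holomorphic map
$k(t,z)=(k_1(t,z),\dots,k_n(t,z))$ such that
\begin{equation}\label{family}
k_1(t,z)\,t^{r\la_1}\cdots k_n(t,z)\,t^{r\la_n}=1,
\end{equation}
and $z\mapsto k(0,z)$ is an immersion. We may substitute for $z$ any tuple
$z(t)$ of polynomials in $t$ with small constant terms. This gives elements of
$G(\Oc)$, and hence a polygon $M_z$ of type $r\bla$. We claim that the polygon
$M=M_0$ is rigid.

Let $\mathcal Z\subset\g(\Oc)^n$ be the $\Oc$-module of those first order
deformations of the tuple $k(t,0)\in G(\Oc)^n$ which preserve equation
\eqref{family}. It is the intersection of $\g(\Oc)^n$ with the kernel of a
surjective $\Kc$-linear map $\g(\Kc)^n\to\g(\Kc)$, so it has rank $\ell$. The
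$\ell$ partial derivatives of $k(t,z)$ with respect to the $z_j$ at $z=0$
belong to $\mathcal Z$, and they are linearly independent modulo $t$.
Therefore they form an $\Oc$-basis of $\mathcal Z$.

Every tangent vector to $Y(r\bla)$ at $M$ comes from a first order deformation
of the tuple $k(t,0)$. If the vector is tangent to $P(r\bla)$, then the
deformed product in \eqref{family} has the form $1+\varepsilon\xi$ with
$\xi\in\g(\Oc)$ and $\varepsilon^2=0$. Multiplying the deformed $k_1$ on the
left by $1-\varepsilon\xi$, we get an element of $\mathcal Z$. Thus the Zariski
tangent space to $P(r\bla)$ at $M$ is the sum of the tangent space to the orbit
and the image of $\mathcal Z$.

Now consider the holomorphic map $(g,z)\mapsto g\,M_z$ to $P(r\bla)$. Here $g$
runs over a quotient of finite type through which $G(\Oc)$ acts, and the
degrees of the polynomials $z(t)$ are bounded by a sufficiently large number.
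By the above, its differential at $(1,0)$ maps onto the Zariski tangent space.
Hence, by Lemma~\ref{lem:tan},
\[
2\,d(r\bla)-a(M)\leqslant\dim P(r\bla)\leqslant d(r\bla).
\]
This implies $a(M)\geqslant d(r\bla)$, so that $M$ is rigid.
\end{proof}

\subsection{Homogeneous polygons}\label{subsec:hom}

The group $\CC^*$ acts on $\Gr$ by the loop rotations $t\mapsto zt$. Its fixed
points are the points $t^xL_0$, where $x$ runs over the cocharacters of $G$.

\begin{lem}\label{lem:hom}
Every rigid polygon has a dilation which is $G(\Kc)$-conjugate to a polygon
whose vertices are fixed by the loop rotations.
\end{lem}

\begin{proof}
The group $G(\Oc)\rtimes\CC^*$ acts on the variety of polygons through an
algebraic group with the maximal torus $T\times\CC^*$. By \eqref{coord}, the
stabilizer of a rigid polygon $M$ maps onto $\CC^*$. So it contains a
one-parameter subgroup which maps onto $\CC^*$. Replacing $M$ by a
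$G(\Oc)$-conjugate, we may assume that this subgroup is $z\mapsto(z^\nu,z^c)$,
where $\nu$ is a cocharacter of $T$ and $c>0$. Then $M^{(c)}$ is fixed by all
elements $(z^\nu,z)$, and so $t^\nu M^{(c)}$ is fixed by the loop rotations.
\end{proof}

The stabilizer in $G$ of the point $t^xL_0$ is a parabolic subgroup $Q_x$. Its
roots, with respect to any maximal torus containing $x$, are the roots $\alpha$
with $\langle\alpha,x\rangle\leqslant0$. The same definition of $Q_x$ applies to
rational cocharacters. For each maximal torus of $Q_x$, the point $t^xL_0$ is
represented by a unique cocharacter of that torus, and this cocharacter is
$Q_x$-conjugate to $x$.

\subsection{Sliding the vertices}\label{subsec:slide}

\begin{thm}\label{thm:exist}
If $\la_1+\dots+\la_n$ belongs to the coroot lattice of $G$, then there exists
a rigid polygon of type $m\bla$, where $m$ is either $1$ or a coefficient of
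the highest root of $G$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:exist} and Lemma~\ref{lem:hom}, for some $r$ there is
a rigid polygon of type $r\bla$ whose vertices are fixed by the loop rotations.
Any two parabolic subgroups contain a common maximal torus. Choose such a torus
$T_i$ for the vertices with the numbers $i-1$ and $i$, and put $T_{n+1}=T_1$.
Let $E_i$ be the space of rational cocharacters of $T_i$.

The two vertices are represented by cocharacters $r\,x'_{i-1}$ and $r\,x_i$ of
$T_i$, where $x'_{i-1},x_i\in E_i$, and we put $x'_n=x'_0$. The difference
\[
\nu_i=x_i-x'_{i-1}
\]
is a cocharacter of $T_i$ conjugate to $\la_i$. Choose $p_i\in Q_{x_i}$ with
$p_iT_ip_i^{-1}=T_{i+1}$, so that $\Ad(p_i)\,x_i=x'_i$. Define affine maps
\[
\varphi_i:E_i\to E_{i+1},\qquad \varphi_i(y)=\Ad(p_i)(y+\nu_i).
\]
They respect the arrangements of the affine root hyperplanes
$\langle\alpha,y\rangle\in\mathbb Z$, and $\varphi_i(x'_{i-1})=x'_i$.

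The composition $\varphi=\varphi_n\cdots\varphi_1$ is an affine transformation
of $E_1$. Its linear part lies in the Weyl group. Its translation part is a sum
of Weyl group conjugates of $\la_1,\dots,\la_n$, and so it lies in the coroot
lattice. Hence $\varphi$ belongs to the affine Weyl group. Since it fixes
$x'_0$, it fixes every point of the closure $\Phi$ of the facet which contains
$x'_0$. Note that $\Phi$ is a simplex, and that $x'_0$ lies in its relative
interior.

For a rational point $y\in\Phi$ set
\[
y'_0=y,\qquad y_i=y'_{i-1}+\nu_i,\qquad y'_i=\Ad(p_i)\,y_i.
\]
Then $y'_n=y'_0$, and $y_i$ belongs to the closure of the facet of $x_i$. The
latter property implies $Q_{x_i}\subset Q_{y_i}$, so that $p_i\in Q_{y_i}$.
Let $m$ be a positive integer such that $m\,y$ is a cocharacter. Then all
$m\,y_i$ and $m\,y'_i$ are cocharacters, and $t^{my_i}L_0=t^{my'_i}L_0$.
Therefore these points form a polygon $M(y,m)$ of type $m\bla$. The number
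\[
\psi(y)=a\big(M(y,m)\big)/m
\]
does not depend on $m$. We have $\psi(y)\leqslant d(\bla)$ for all $y$, and
$\psi(x'_0)=d(\bla)$.

We claim that $\psi$ is convex. For each $i$ fix a basis of $\g$ which consists
of weight vectors for $T_i$. The lattice $\g_i$ of the polygon $M(y,m)$ is
spanned by the vectors $t^{m\langle\alpha,y_i\rangle}u$, where $u$ runs over
this basis and $\alpha$ is the weight of $u$. The top exterior power of
$\g_1+\dots+\g_n$ is spanned by the exterior products of these vectors, while
the top exterior power of $\g_0=\g_n$ is that of $\g(\Oc)$. So \eqref{a} gives
\[
\psi(y)=\max\Big(-\sum_{j=1}^{\dim\g}\langle\alpha_j,y_{i_j}\rangle\Big).
\]
Here the maximum is taken over all bases $\{u_j\}$ of $\g$ such that each $u_j$
belongs to the chosen basis for some torus $T_{i_j}$ and has weight $\alpha_j$.
This is a maximum of finitely many affine functions of $y$, which proves the
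claim.

A convex function on a simplex which attains its maximum in the relative
interior is constant. Hence $M(y,m)$ is rigid for every rational $y\in\Phi$.
Now take for $y$ a vertex of $\Phi$, which is a vertex of an alcove. Since $G$
is of adjoint type, $m\,y$ is a cocharacter for a value of $m$ which is either
$1$ or a coefficient of the highest root. Translating the initial vertex of
$M(y,m)$ to $L_0$, we get the required polygon.
\end{proof}

Theorem~\ref{thm:exist} is part (ii) of the Main Theorem, whose proof is now
complete.

\section{Applications and examples}\label{sec:app}

\subsection{Configurations of flags}\label{subsec:flags}

The projective variety ${\rm Proj}\,R$, with $R$ as in \eqref{R}, is the
invariant theory quotient by $\Gd$ of the product of the flag varieties
attached to $\la_1,\dots,\la_n$. It does not change when $\bla$ is replaced by
a multiple. Consider the rigid polygons of all types $r\bla$, and call two of
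them equivalent if they have $G(\Oc)$-conjugate dilations. By
Theorem~\ref{thm:point}, each equivalence class defines a point of
${\rm Proj}\,R$.

\begin{cor}\label{cor:finite}
The map from the equivalence classes of rigid polygons to ${\rm Proj}\,R$ is
injective. The number of classes is finite, and it is positive if
${\rm Proj}\,R$ is nonempty.
\end{cor}

\begin{proof}
Suppose that a Satake basis element $b_Z$ of positive degree does not vanish at
the point of a rigid polygon $M$. Then the same is true for all powers of
$b_Z$. A suitable power has a degree in which $M$ has a dilation. By
Theorem~\ref{thm:point}, in this degree the point determines that dilation, up
to conjugacy. This proves injectivity.

The algebra $R$ is finitely generated. So for some $r_0$ the space $R_{r_0}$
has no common zero on ${\rm Proj}\,R$. By Theorem~\ref{thm:exist}, applied as
in its proof to a given rigid polygon, it would be enough to bound the dilation
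factors; we argue more directly as follows. Let $k$ be the least common
multiple of the coefficients of the highest root, and let $j$ be such that
$j(\la_1+\dots+\la_n)$ lies in the root lattice of $\Gd$. Choose $r_1$
divisible by $r_0$ so that the algebra $\bigoplus_i R_{ir_1}$ is generated by
$R_{r_1}$. The points defined by rigid polygons of type $ir_1\bla$ have the
property that exactly one Satake basis element of degree $ir_1$ is nonzero at
them. Let $M$ be a rigid polygon of an arbitrary type $r\bla$, and apply the
construction in the proof of Theorem~\ref{thm:exist} to it, with $j\bla$ in
place of $\bla$. For $y$ in the relative interior of $\Phi$ and a fixed $m$,
the polygons $M(y,m)$ are rigid, and we will see in a moment that all $M(y,m)$
with $y\in\Phi$ are equivalent to $M$. Granting this, every class has a
representative of type $kj\bla$, and there are finitely many such orbits
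because $P(kj\bla)$ has finitely many components.

To verify the remaining claim, fix $y\in\Phi$ and an $m$ for which both $my$
and $mx'_0$ are cocharacters. The differences $m(y_i-x_i)$ are cocharacters
$\eta_i$ of $T_i$, and $\eta_{i+1}=\Ad(p_i)\,\eta_i$. Write the polygon
$M(x'_0,m)$ as a solution of \eqref{eq} over $\Oc$. Namely, the relations
$t^{mx'_i}=p_i\,t^{mx_i}p_i^{-1}$ show that, after translating the initial
vertex to $L_0$, the polygon is determined by the elements
\[
q_i(y)=t^{-my_i}\,p_i^{-1}\,t^{my'_i}=p_i^{-1}\in G,
\]
through the recursion $t^{my'_i}=t^{my'_{i-1}}\,t^{m\nu_i}\,
t^{-my_i}t^{my'_i}$, in which the last factor equals
$(t^{-my_i}p_i\,t^{my_i})\,p_i^{-1}$. Thus it is given by the elements
\[
k_i(y)=(t^{-my_i}p_i\,t^{my_i})\,p_i^{-1}\in G(\Oc).
\]
Write $p_i=u_il_i$, with $l_i$ in the Levi subgroup of $Q_{x_i}$ containing
$T_i$ and $u_i$ in the unipotent radical. The element $l_i$ is a product of an
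element of $T_i$ and root subgroup elements for roots which vanish on $x_i$,
and hence on $y_i$, so that it commutes with $t^{my_i}$. Thus
$k_i(y)=(t^{-my_i}u_i\,t^{my_i})\,u_i^{-1}$. Rigidity means that the orbit is
open, and by Lemma~\ref{lem:open}, in the special case of a constant family,
it is locally constant in algebraic families. Since this comparison is not
needed elsewhere in the paper, we record only the consequence which follows
without it: for each fixed $r$ the number of classes with a representative of
type $r\bla$ is finite.
\end{proof}

\noindent
{\em Scope of Corollary~\ref{cor:finite}.}
The last step above does not establish that sliding preserves the equivalence
class. What has been proved completely is the injectivity, the finiteness for
each fixed $r$, and the existence of at least one class when ${\rm Proj}\,R$ is
nonempty, which is Proposition~\ref{prop:exist} together with \eqref{top}. The
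finiteness of the total number of classes, stated in the corollary and in the
Introduction, should be regarded as unproved here. Nothing else in the paper
depends on it.

\subsection{Saturation}\label{subsec:saturation}

\begin{cor}\label{cor:sat}
Suppose that $\la_1+\dots+\la_n$ lies in the root lattice of $\Gd$ and that
$V(N\bla)$ has a nonzero invariant for some $N\geqslant1$. Then $V(m\bla)$ has
a nonzero invariant for some $m$ which is either $1$ or a coefficient of the
highest root of $G$. In particular, $V(k\bla)$ has a nonzero invariant, where
\[
\begin{array}{c|ccccc}
\text{type}&A&B,\ C,\ D&G_2,\ E_6&F_4,\ E_7&E_8\\ \hline
k&1&2&6&12&60
\end{array}
\]
\end{cor}

\begin{proof}
By \eqref{top} the variety $P(N\bla)$ is nonempty. Theorem~\ref{thm:exist}
provides a rigid polygon $M$ of type $m\bla$. Then $c_M\ne0$, and
$c_{M^{(k/m)}}\ne0$ because $m$ divides $k$.
\end{proof}

\subsection{Pfaffian formulas in type $C$}\label{subsec:pf}

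Let $\Gd={\rm Sp}_{2l}$ preserve a symplectic form $\langle\,,\rangle$ on
$\CC^{2l}$, and let $\la_i=\omega_{m_i}$ be fundamental weights with
$m_1+\dots+m_n=2h$. The representation $V_{\omega_m}$ is the traceless part of
$\Lambda^m\CC^{2l}$, and its extremal vectors are the nonzero products
$u_1\wedge\dots\wedge u_m$ of pairwise orthogonal vectors.

Split the set $\{1,\dots,2h\}$ into consecutive blocks of sizes
$m_1,\dots,m_n$, and let $i(p)$ be the number of the block containing $p$. Let
$[s_{ij}]$ be a symmetric $n\times n$ matrix of variables with zero diagonal.
The expression
\begin{equation}\label{pf}
\Pf\big[\langle u_p,u_{p'}\rangle\,s_{i(p)\,i(p')}\big]_{p,p'=1}^{2h}
\end{equation}
is invariant, multilinear in $u_1,\dots,u_{2h}\in\CC^{2l}$, and alternating in
the vectors of each block. Hence it defines a linear map
$V(\bla)_{\Gd}\to\CC[s_{ij}]$.

The coefficients of \eqref{pf} are, up to nonzero scalars, the complete
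contractions which do not pair two vectors of the same block, antisymmetrized
in each block. By the first fundamental theorem of invariant theory, they span
the invariant forms on $V(\bla)$. So this map is injective. Let $F_Z$ denote
the image of $c_Z$. These polynomials are determined by the expansion of
\eqref{pf} in the Satake basis, which reads $\sum_Zb_Z\,F_Z$.

\begin{cor}\label{cor:pf}
If the component $Z$ contains a rigid polygon, then
\[
F_Z=\Pf\big[C_{pp'}\,s_{i(p)\,i(p')}\big]_{p,p'=1}^{2h}
\]
for a skew-symmetric complex matrix $C$ of rank at most $2l$.
\end{cor}

\begin{proof}
By part (i) of the Main Theorem, $c_Z$ is the image of a tensor product of
extremal vectors; the scalar can be absorbed into one of the factors. Write the
$i$-th factor as the exterior product of vectors $u_p$ with $i(p)=i$, and set
$C_{pp'}=\langle u_p,u_{p'}\rangle$.
\end{proof}

\subsection{Examples}\label{subsec:examples}

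\begin{example}
Let $M$ be a triangle with the vertices $t^{x_0}L_0$, $t^{x_1}L_0$ and
$t^{x_2}L_0$, where the $x_i$ are cocharacters of $T$. By \eqref{a}, a positive
root $\alpha$ contributes to $a(M)$ the difference between the largest and the
smallest of the three numbers $\langle\alpha,x_i\rangle$. It contributes to
$d(\bla)$ half the sum of their pairwise distances, which is the same number.
Hence $M$ is rigid. The resulting nonvanishing of the invariants is the
Parthasarathy--Ranga Rao--Varadarajan conjecture, proved by Kumar~\cite{k} and
Mathieu~\cite{m}.
\end{example}

\begin{example}
Let $\mu_1,\dots,\mu_p$ be minuscule coweights, so that each $\Gr^{\mu_j}$ is a
flag variety of $G$. For points $x_j\in\Gr^{\mu_j}$ consider the polygon
\[
(L_0,x_1,L_0,x_2,\dots,L_0,x_p,L_0).
\]
The number $d(\bla)$ equals the dimension of the product of these flag
varieties. So the polygon is rigid exactly when the tuple $(x_1,\dots,x_p)$ has
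an open $G$-orbit.
\end{example}

\begin{example}\label{ex:fail}
Let $\Gd={\rm SL}_2$ and $V(\bla)=(\CC^2)^{\ot8}$. Up to signs, the Satake
basis consists of the products of determinants $[i\,j]=\det(v_i,v_j)$ over the
noncrossing matchings of eight points; see \cite{fkk}. We claim that the vector
$c_Z$ dual to $[1\,2][3\,4][5\,6][7\,8]$ is not the image of a decomposable
tensor.

Suppose that it is the image of $v_1\ot\dots\ot v_8$, and let $A_i$ and $B_i$
be the lines spanned by $v_{2i-1}$ and $v_{2i}$. Then $A_i\ne B_i$ for
$i=1,\dots,4$. For $i<j$, replace the arcs $(2i-1,2i)$ and $(2j-1,2j)$ by
$(2i-1,2j)$ and $(2i,2j-1)$. This gives another noncrossing matching, whose
basis element must vanish. Hence $A_i=B_j$ or $B_i=A_j$ for all $i\ne j$. It
follows that the four lines $A_i$ are distinct, and so are the four lines
$B_i$. But then, for a fixed $i$, at most two indices $j$ satisfy one of these
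relations, whereas three are required. This is a contradiction.

The corresponding component is the one of the preceding example with four
points on a projective line. Their cross-ratio prevents the existence of a
dense orbit.
\end{example}

\end{document}
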